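# Classical realizability models of ZF are exactly the symmetric extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every model of ZF obtained by Krivine's classical realizability is a symmetric extension of an elementary extension of the ground model. Conversely, every symmetric extension is a realizability model. So the countable realizability models are exactly the countable models of ZF that satisfy Blass's axiom of Small Violations of Choice, and the two methods make the same sentences true. We also show that a tripos over Set whose topos is a Grothendieck topos is a forcing tripos, which answers a question of Hyland, Johnstone and Pitts.

## 1. Introduction

Classical realizability builds models of ZF from *realizability algebras*, of which forcing posets are a degenerate case [K1]. Miquel [M1] showed that forcing and realizability are instances of one construction, the tripos of an implicative algebra. He proved that classical implicative algebras give the same triposes as classical realizability, and he characterized those that give forcing triposes.

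The remaining algebras can produce models in which choice fails in unfamiliar ways. The basic question is whether these models of set theory are new. Karagila [Ka] asked whether realizability is "truly a new tool", or whether its models correspond to symmetric extensions.

**Previous results.**

- Krivine [K2] proved that every realizability model has an inner model $W$ that is an elementary extension of the ground model.
- Karagila [Ka] reproved by symmetric extensions the consistency results given by two of Krivine's models.
- Krivine [K3] showed that choice can be forced over the models of one family of algebras, whose characteristic Boolean algebra has four elements. Those particular models are therefore symmetric extensions (see [Ka]).

We know of no earlier answer for arbitrary algebras, and of no general converse.

**New results.** We settle both directions. Algebras and symmetric systems are sets in a ground model $M$ of ZFC. We write $N_\in$ for the model of ZF underlying a realizability model $N$. Precise conventions are in §2.

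**Theorem A.** *Let $N$ be any realizability model of any coherent realizability algebra in $M$. Then $N_\in$ is a symmetric extension of Krivine's inner model $W\succ M$.*

**Theorem B.** *For every symmetric system $\mathcal S\in M$ there is a coherent realizability algebra $\mathcal A\in M$ such that:*

1. *every symmetric extension of $M$ by $\mathcal S$ is isomorphic to $N_\in$ for some realizability model $N$ of $\mathcal A$;*
2. *a sentence of set theory is realized in $\mathcal A$ if and only if $\mathcal S$ forces it.*

Blass's axiom SVC says that there is a set $S$ such that every nonempty set is a surjective image of $\lambda\times S$ for some ordinal $\lambda$.

**Corollary 1.** *A countable model of ZF is isomorphic to $N_\in$ for some realizability model $N$ if and only if it satisfies SVC.*

**Corollary 2.** *For each sentence $\varphi$ of set theory, ZFC proves: $\varphi$ is realized in some coherent realizability algebra if and only if $\varphi$ is forced by some symmetric system.*

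**Corollary 3.** *Choice can be forced by a set forcing over every realizability model $N_\in$. If $N_\in$ already satisfies choice, it is a set-generic extension of $W$.*

The correspondence does not lift to toposes. The next theorem extends Miquel's characterization of forcing triposes [M1, Theorem 4.13]. It answers the question in [HJP, p. 228], recorded as open in [FS, §3], of whether inequivalent triposes over Set can give the same localic topos.

**Theorem C.** *If the topos of a tripos over Set is a Grothendieck topos, then the tripos is isomorphic to the forcing tripos $I\mapsto H^I$, where $H$ is the algebra of subobjects of $1$.*

**Ideas of the proofs.** The individuals of a realizability model behave like sections over a Boolean algebra, and $W$ is the stalk at one ultrafilter. For Theorem A we show that, away from this ultrafilter, there is only a set of individuals up to bisimulation. The set denoted by an individual depends only on its value in $W$ and its bisimulation type.

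For Theorem B we build a tripos inside the symmetric extension from powers of an ultrapower of $M$. Countable saturation makes its predicates closed under quantification.

## 2. Preliminaries

Models are countable, so that generic filters exist. They need not be well-founded. As in [K2], a *ground model* $M$ is a model of ZFC with a global well-ordering of type Ord, which may appear in the axiom schemes. Every countable model of ZFC can be expanded in this way [Fe].

### 2.1 Realizability models

We follow [K3, §§1–2]. A realizability algebra has a set $\Lambda$ of terms, a set $\Pi$ of stacks, a pole, and a set of proof-like terms. The language has relation symbols $\not\varepsilon,\notin,\subset$, and a function symbol for each function $M^k\to M$ definable with parameters in $M$, including constants.

Each closed formula $F$ has a falsity value $\|F\|\subseteq\Pi$. A term $\xi$ realizes $F$, written $\xi\Vdash F$, if $\xi\star\pi$ is in the pole for all $\pi\in\|F\|$. We have $\|\bot\|=\Pi$, $\|\top\|=\emptyset$, and
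$$\|x\not\varepsilon y\|=\{\pi\in\Pi:(x,\pi)\in y\},\qquad \|\forall x\,F(x)\|=\bigcup_{x\in M}\|F(x)\|,$$
$$\|F\to F'\|=\{\xi\cdot\pi:\xi\Vdash F,\ \pi\in\|F'\|\}.$$
We will not need the recursive clauses for $\notin$ and $\subset$.

A sentence is *realized* if a proof-like term realizes it. Realized sentences are closed under classical deduction, and the algebra is *coherent* if $\bot$ is not realized. A *realizability model* is any two-valued model $N$ of the realized sentences, taken modulo Leibniz equality. Its elements are called *individuals*.

We use five results of Krivine. All are stated in [K3, §2], and (R5) is the main theorem of [K2].

**(R1)** $N$ satisfies $\mathrm{ZF}_\varepsilon$. In particular $\varepsilon$ satisfies Pairing, Union, Power Set and Infinity, as well as Separation, Collection and $\varepsilon$-induction for all formulas. It need not be extensional. Write $x\simeq y$ for $x\subset y\wedge y\subset x$. Then
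$$x\in y\iff(\exists z\,\varepsilon\,y)\ x\simeq z,\qquad x\subset y\iff(\forall z\,\varepsilon\,x)\ z\in y,$$
and $N_\in=N/{\simeq}$ is a model of ZF. The quotient map satisfies $\operatorname{val}(y)=\{\operatorname{val}(x):x\,\varepsilon\,y\}$.

**(R2)** Every sentence $\forall\bar x\,(t_1=u_1\wedge\dots\wedge t_n=u_n\to t=u)$ that is true in $M$ is true in $N$.

For a formula $\varphi$ of the language of $M$, let $\langle\varphi(\bar x)\rangle$ be the symbol for its characteristic function. Let $\gimel E=E\times\Pi$. In $N$ we have $x\,\varepsilon\,\gimel E$ if and only if $\langle x\in E\rangle=1$. The $\varepsilon$-elements of $\gimel2$ form a Boolean algebra $B$, in which every $\langle\varphi\rangle$ takes its values.

**(R3)** Put $\|t=u\hookrightarrow F\|=\|F\|$ if $t=u$, and $\emptyset$ otherwise. The equivalence of $t=u\hookrightarrow F$ with $t=u\to F$ is realized uniformly.

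**(R4)** For each formula $F(y,\bar x)$ there is a function symbol $f$ such that $N$ satisfies
$$\forall\bar x\,\bigl(\exists y\,F(y,\bar x)\to(\exists a\,\varepsilon\,\gimel\Pi)\,F(f(a,\bar x),\bar x)\bigr).$$

**(R5)** There are an ultrafilter $\mathcal D$ on $B$, a transitive class $W\subseteq N_\in$ containing all ordinals, and a surjection $x\mapsto[x]$ from $N$ onto $W$, all definable in $N$, such that
$$W\models\varphi([x_1],\dots,[x_n])\iff\langle\varphi(x_1,\dots,x_n)\rangle\in\mathcal D.$$
The surjection is the quotient by $\mathcal D$ followed by the Mostowski collapse. In particular $W$, with the induced global well-ordering, is an elementary extension of $M$.

**Working in $N$.** A *class* is a class definable in $N$ with parameters. It is *small* if it equals $\{x:x\,\varepsilon\,p\}$ for some $p$. By (R1), small classes are closed under subclasses, finite products, definable images and unions of small families.

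Every set of $N_\in$ has a small class of representatives, and a definable map into $N_\in$ sends small classes to sets. Thus $N_\in$ satisfies Separation and Collection for all classes of $N$. Well-founded recursion is justified in the usual way, with small classes compared by their elements and values in $N_\in$ compared by $\simeq$.

Power Set and Collection give the following principle.

> $(\ast)$ If a subclass $\operatorname{inv}(y)$ of a fixed small class is definably assigned to each member $y$ of a class, then all values of $\operatorname{inv}$ are attained on a small class of $y$'s.

### 2.2 Symmetric extensions

A symmetric system consists of a poset, a group of its automorphisms, and a normal filter of subgroups. Its extensions consist of the values of the hereditarily symmetric names. It *forces* a sentence if every condition symmetrically forces it.

By an inner model $W$ of $U$ we mean a transitive class model of ZF with the same ordinals, such that $U$ satisfies ZF with a predicate for $W$. We write $W(X)$ for the least inner model that includes $W$ and contains $X$.

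**(S1)** (Grigorieff [Gr]; see [U2, Theorem 2.2 and Lemmas 4.1, 4.2, 5.8].) Let $W$ be an inner model of $U\models\mathrm{ZF}$.

- If some set-generic extension of $U$ is a set-generic extension of $W$, then $U$ is a symmetric extension of $W$.
- If $U$ is a symmetric extension of $W$, then $U=W(X)$ for some $X\in U$. If moreover both satisfy choice, then $U$ is a set-generic extension of $W$.

**(S2)** (Blass [Bl], Usuba [U2, Proposition 5.4].) For $U\models\mathrm{ZF}$, the following are equivalent: $U$ satisfies SVC; some poset in $U$ forces choice; $U$ is a symmetric extension of an inner model of ZFC.

**(S3)** (Bukovský [Bu]; see [U1, Fact 3.9].) Let $W$ be an inner model of $V$, both satisfying ZFC, and let $\chi$ be regular and uncountable in $V$. Suppose that for every function $g:\lambda\to\mathrm{Ord}$ in $V$ there is a function $H\in W$ with $g(\xi)\in H(\xi)$ and $|H(\xi)|<\chi$ for all $\xi<\lambda$. Then $V$ is a set-generic extension of $W$.

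## 3. Proof of Theorem A

Fix $N$ and put $U=N_\in$. Ordinals are those of $U$. Computing in $W$, let
$$\kappa=\max(\aleph_0,|[\Pi]|),\qquad\theta=\kappa^+.$$

In $M$, let $m(b,x,y)$ be $x$ if $b=1$ and $y$ otherwise, and put $bx=m(b,x,\emptyset)$. By (R2), the following hold in $N$ for all $b\in B$:
$$\langle m(b,x,y)=x\rangle\ge b,\qquad\langle m(b,x,y)=y\rangle\ge\neg b,\qquad b(bx)=bx,$$
$$\langle x=x'\rangle\wedge\langle\varphi(x,\bar z)\rangle\le\langle\varphi(x',\bar z)\rangle .$$
In particular, if $b\in B\setminus\mathcal D$, then $[b]=0$ and $[bx]=\emptyset$ for every $x$.

### 3.1 Covering

Krivine uses (R4) in [K2] to construct $\mathcal D$. We use it to obtain a covering property.

**Lemma 3.1.** *Let $h$ be a partial function from $N^k$ to $W$, defined in $N$ by a formula. There is a function $H:W^k\to W$, definable in $W$, whose values have $W$-cardinality at most $\kappa$, such that*
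$$h(x_1,\dots,x_k)\in H([x_1],\dots,[x_k])$$
*whenever the left side is defined.*

*Proof.* Apply (R4) to the formula $[y]=h(\bar x)$, obtaining $f$. In $M$ put $H_0(\bar x)=\{f(a,\bar x):a\in\Pi\}$. Let $H$ be the function with the same definition in $W$. Its values have size at most $\kappa$ by elementarity.

If $h(\bar x)$ is defined, it equals $[f(a,\bar x)]$ for some $a\,\varepsilon\,\gimel\Pi$. By (R2), $\langle f(a,\bar x)\in H_0(\bar x)\rangle=1$. Now apply (R5). ∎

**Lemma 3.2.** *Let $d\in W$ and let $g:d\to\mathrm{Ord}$ belong to $U$. There is a function $H\in W$ with $g(z)\in H(z)$ and $|H(z)|^W\le\kappa$ for all $z\in d$.*

*Proof.* Apply Lemma 3.1 to $h(x,p)=\operatorname{val}(p)([x])$, defined when this is an ordinal. This gives a function $H'$. Choose $p$ with $\operatorname{val}(p)=g$, and put $H(z)=H'(z,[p])$ for $z\in d$. ∎

### 3.2 Bisimulation away from $\mathcal D$

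Let $\tau$ be the constant $\{(\pi,\pi):\pi\in\Pi\}$. Let $L$ be the small class of its $\varepsilon$-elements in $N$.

**Lemma 3.3.** *In $N$, $x\,\varepsilon\,y$ if and only if $\langle(x,a)\in y\rangle=1$ for some $a\in L$.*

*Proof.* In $M$ we have $\|a\not\varepsilon\tau\|=\{a\}\cap\Pi$. Hence, for all $x,y\in M$,
$$\bigl\|\forall a\,(\langle(x,a)\in y\rangle=1\hookrightarrow a\not\varepsilon\tau)\bigr\|=\{\pi\in\Pi:(x,\pi)\in y\}=\|x\not\varepsilon y\|.$$
Apply (R3) and negate both sides. ∎

We regard $L$ as a set of labels. For $b\in B$ and $a\in L$, define the class of *children* of $y$ by
$$C_b(y,a)=\{x:\ x=bx\text{ and }\langle(x,a)\in y\rangle\ge b\}.$$
Define relations $\sim^b_\alpha$ by recursion on $\alpha$, as in the Scott analysis of a structure:

> $y\sim^b_\alpha y'$ if, for all $\beta<\alpha$ and $a\in L$, every member of $C_b(y,a)$ is $\sim^b_\beta$-related to a member of $C_b(y',a)$, and conversely.

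This recursion can be carried out in $N$. Suppose $\langle E\text{ is transitive and }\emptyset\in E\rangle=1$. By (R2), the $\varepsilon$-elements of $\gimel E$ form a small class closed under children. Any two individuals $y,y'$ lie in such a class, obtained by applying the function symbol $\operatorname{trcl}(\{y,y',\emptyset\})$. On that class the definition is an ordinary transfinite recursion, and its result does not depend on $E$.

Each $\sim^b_\alpha$ is an equivalence relation, and these relations decrease as $\alpha$ grows. If $\langle y=y'\rangle\ge b$, then $y$ and $y'$ have the same children. Therefore
$$\langle y=y'\rangle\ge b\quad\Longrightarrow\quad y\sim^b_\alpha y'\ \text{ for all }\alpha.\tag{1}$$

**Lemma 3.4.** *If $b\in B\setminus\mathcal D$, then $\sim^b_\theta$ and $\sim^b_{\theta+1}$ coincide.*

*Proof.* Let $\delta(y,y',b)$ be the ordinal $\alpha$, if there is one, with $y\sim^b_\alpha y'$ and $y\not\sim^b_{\alpha+1}y'$. Apply Lemma 3.1 to $\delta$, obtaining $H$. Fix $b\notin\mathcal D$. By (1), whenever $\delta(y,y',b)$ is defined,
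$$\delta(y,y',b)=\delta(by,by',b)\in H(\emptyset,\emptyset,0).$$
The set on the right belongs to $W$ and has size at most $\kappa$ there. So it omits some $\alpha<\theta$. For this $\alpha$, the relations $\sim^b_\alpha$ and $\sim^b_{\alpha+1}$ coincide.

We show by induction on $\gamma$ that $\sim^b_\alpha$ is contained in $\sim^b_\gamma$. If $y\sim^b_\alpha y'$, then $y\sim^b_{\alpha+1}y'$, so their children can be matched by $\sim^b_\alpha$. By the induction hypothesis they are then matched by $\sim^b_\beta$ for every $\beta<\gamma$. Hence $y\sim^b_\gamma y'$.

So the relations are constant from $\alpha$ onwards. ∎

Write $y\approx_\alpha y'$ if $y\sim^b_\alpha y'$ for all $b\in B\setminus\mathcal D$.

**Lemma 3.5.** *For every $\alpha$ there is a small class that meets every $\approx_\alpha$-class.*

*Proof.* We use induction on $\alpha$. By the induction hypothesis, Collection and Union, one small class $R$ meets every $\approx_\beta$-class for every $\beta<\alpha$. Put
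$$\operatorname{inv}(y)=\{(b,\beta,a,r)\in(B\setminus\mathcal D)\times\alpha\times L\times R:\ x\sim^b_\beta r\text{ for some }x\in C_b(y,a)\},$$
where ordinals below $\alpha$ are taken from a small class of representatives.

Suppose $\operatorname{inv}(y)=\operatorname{inv}(y')$. Let $b\notin\mathcal D$, $\beta<\alpha$ and $x\in C_b(y,a)$. Choose $r\in R$ with $x\approx_\beta r$. Then $(b,\beta,a,r)\in\operatorname{inv}(y')$, so some $x'\in C_b(y',a)$ satisfies $x'\sim^b_\beta r\sim^b_\beta x$. By symmetry, $y\approx_\alpha y'$.

The lemma now follows from $(\ast)$. ∎

**Lemma 3.6.** *If $[y]=[y']$ and $y\approx_\theta y'$, then $\operatorname{val}(y)=\operatorname{val}(y')$.*

*Proof.* Let $b=\neg\langle y=y'\rangle$. Then $b\notin\mathcal D$. Define a symmetric relation $Z$ by
$$u\mathrel Zu'\iff u\sim^b_\theta u'\ \text{ and }\ \langle u=u'\rangle\ge\neg b .$$
We have $y\mathrel Zy'$. We claim that if $u\mathrel Zu'$ and $x\,\varepsilon\,u$, then $x\mathrel Zx'$ for some $x'\,\varepsilon\,u'$.

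By Lemma 3.3, choose $a\in L$ with $\langle(x,a)\in u\rangle=1$. Then $bx\in C_b(u,a)$. By Lemma 3.4, $u\sim^b_{\theta+1}u'$. So there is $z\in C_b(u',a)$ with $bx\sim^b_\theta z$. Put $x'=m(b,z,x)$. Then
$$\langle(x',a)\in u'\rangle\ \ge\ \langle x'=z\rangle\wedge\langle(z,a)\in u'\rangle\ \ge\ b,$$
$$\langle(x',a)\in u'\rangle\ \ge\ \langle x'=x\rangle\wedge\langle u=u'\rangle\wedge\langle(x,a)\in u\rangle\ \ge\ \neg b.$$
Thus $\langle(x',a)\in u'\rangle=1$, and $x'\,\varepsilon\,u'$ by Lemma 3.3. Moreover $\langle x=x'\rangle\ge\neg b$, and (1) gives
$$x\sim^b_\theta bx\sim^b_\theta z\sim^b_\theta x'.$$
This proves the claim.

By the claim, the symmetry of $Z$ and $\varepsilon$-induction on $u$, $u\mathrel Zu'$ implies $\operatorname{val}(u)=\operatorname{val}(u')$. ∎

### 3.3 Small violations of choice

**Proposition 3.7.** *$U$ satisfies SVC.*

*Proof.* By Lemma 3.5, take a small class $R$ that meets every $\approx_\theta$-class. Let $(w_\xi)_{\xi\in\mathrm{Ord}}$ enumerate $W$ along its global well-ordering. For $r\in R$ put
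$$F(\xi,r)=\operatorname{val}(y)\quad\text{if }[y]=w_\xi\text{ and }y\approx_\theta r.$$
By Lemma 3.6, $F$ is a well-defined partial surjection from $\mathrm{Ord}\times R$ onto $U$.

The class $R$ need not be in bijection with a set of $U$, so one more step is needed. Let $E_\xi$ be the class of pairs $(r,r')\in R^2$ such that $F(\xi,r)$ and $F(\xi,r')$ are defined and equal. Let $\eta(\xi)$ be the least $\eta$ with $E_\eta=E_\xi$. By $(\ast)$, the ordinals $\eta(\xi)$ are all below some ordinal $\mu$. Then $S=F[\mu\times R]$ is a set of $U$.

Since $E_{\eta(\xi)}=E_\xi$, the rule
$$\bigl(\xi,\ F(\eta(\xi),r)\bigr)\longmapsto F(\xi,r)$$
defines a partial surjection from $\mathrm{Ord}\times S$ onto $U$. Its restriction to each $\lambda\times S$ is a set of $U$. By Collection, each set of $U$ is included in the range of one of these restrictions. This gives SVC. ∎

### 3.4 Genericity over $W$

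By Proposition 3.7 and (S2), there are a poset $Q\in U$ and a $U$-generic filter $G\subseteq Q$ with $U[G]\models\mathrm{ZFC}$. Since $W$ is definable in $N$, it is an inner model of $U$, and hence of $U[G]$.

In $U$, choose an ordinal $\nu$ onto which no subset of $Q$ can be mapped. Let $g:\lambda\to\mathrm{Ord}$ be in $U[G]$, with name $\dot g$. In $U$, for each $\xi<\lambda$, the set
$$Y_\xi=\{\eta:\text{some }q\in Q\text{ forces }\dot g(\xi)=\eta\}$$
is an image of a subset of $Q$. So its order type is less than $\nu$. Let $e(\xi,i)$ be its $i$-th element, or $0$ if there is none.

The function $e:\lambda\times\nu\to\mathrm{Ord}$ belongs to $U$. Cover it by $H\in W$ as in Lemma 3.2. Then
$$g(\xi)\in\bigcup_{i<\nu}H(\xi,i)\qquad\text{for all }\xi<\lambda.$$
The sequence of these unions belongs to $W$. Each has size at most $\kappa\cdot|\nu|$ there, and this bound does not depend on $g$.

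Apply (S3) with any regular $\chi$ of $U[G]$ above $\kappa$ and $\nu$. It shows that $U[G]$ is a set-generic extension of $W$. By (S1), $U$ is a symmetric extension of $W$. This proves Theorem A. ∎

## 4. Proof of Theorem B

Recall that a *tripos* over Set [HJP; M1, Definition 4.7] is a contravariant functor $\mathsf P$ from sets to Heyting algebras with two further properties:

- Each map $f^*=\mathsf Pf$ has adjoints $\exists_f$ and $\forall_f$, which satisfy the Beck–Chevalley condition for pullback squares.
- There is a *generic predicate* $\mathrm{Tr}\in\mathsf P(\Sigma)$: every element of $\mathsf P(I)$ is $f^*\mathrm{Tr}$ for some $f:I\to\Sigma$.

Fix a symmetric system $\mathcal S\in M$. Throughout this section $U$ denotes an arbitrary extension of $M$ by $\mathcal S$. It satisfies ZF with predicates for $M$ and its well-ordering.

### 4.1 Invariant names

Call a name *invariant* if it is hereditarily symmetric and fixed by the whole group of $\mathcal S$. Check names are invariant. A family of invariant names in $M$ gives an invariant name for the corresponding indexed family.

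Any set $z$ that is forced to be uniquely defined from invariant names has an invariant name. Indeed, take all pairs $(p,\dot y)$ such that $p\Vdash\dot y\in z$ and $\dot y$ is hereditarily symmetric of rank below a sufficiently large bound.

By (S1), $U=M(V^U_\gamma)$ for all sufficiently large $\gamma$. By density and Collection in $M$, a single $\gamma>0$ is forced to work. Put $X=V_\gamma^U$. Then $X$ is transitive, it has an invariant name, and $U=M(X)$.

Put $C=(2^\omega)^M$, and let $Y=C^X$, computed in $U$. Choose in $M$ a set $\mathcal N$ of invariant names for subsets of $Y$ that represents all such names up to forced equality.

### 4.2 The tripos

In $M$, fix a nonprincipal ultrafilter $\mathcal U$ on $\omega$. Let ${}^*I=I^\omega/\mathcal U$, computed in $M$, and let ${}^*f$ be the map induced by a function $f$. Using Scott's trick, we have ${}^*I\subseteq{}^*J$ when $I\subseteq J$. We identify ${}^*2$ with $2$.

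For sets $I$ and functions $f$ of $M$, define in $U$
$$\Delta I=I\times({}^*I)^X,\qquad\Delta f(i,u)=(f(i),\ {}^*f\circ u).$$
The functor $\Delta$ preserves finite limits, because ultrapowers and powers do.

For $t:I\to C$ in $M$, define $\hat t:{}^*I\to C$ by sending $(i_n)/\mathcal U$ to the pointwise $\mathcal U$-limit of the sequence $t(i_n)$. Note that $\widehat{t\circ f}=\hat t\circ{}^*f$.

A *code over $I$* is a pair of functions $c:I\to\mathcal N$ and $t:I\to C$ in $M$. Write $c_i\subseteq Y$ for the value of the name $c(i)$. The code denotes the set
$$[c,t]=\{(i,u)\in\Delta I:\ \hat t\circ u\in c_i\}.$$
This set belongs to $U$ and has an invariant name. In $M$, let $\mathsf P(I)$ be the set of codes over $I$ modulo forced equality, ordered by forced inclusion.

**Proposition 4.1.** *In $M$, $\mathsf P$ is a tripos of Boolean algebras. Its Boolean operations are the set-theoretic ones, and $f^*$ and $\exists_f$ are inverse and direct image under $\Delta f$.*

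*Proof.* We first show that codes are closed under these operations. In each case §4.1 supplies the required names in $\mathcal N$.

*Complements.* Replace each $c_i$ by $Y\setminus c_i$.

*Intersections.* Given $(c,t)$ and $(c',t')$, let $t''(i)$ interleave $t(i)$ and $t'(i)$. Then $\widehat{t''}$ interleaves $\hat t$ and $\widehat{t'}$. Let $c''_i$ consist of the $y\in Y$ whose pointwise even part is in $c_i$ and whose pointwise odd part is in $c'_i$.

*Inverse images.* We have $(\Delta f)^{-1}[c,t]=[c\circ f,t\circ f]$.

*Direct images.* This step is in the spirit of the Feferman–Vaught theorem. Let $f:I\to J$ and let $(c,t)$ be a code over $I$. Using a fixed enumeration of $2^{<\omega}$, regard subsets of $2^{<\omega}$ as elements of $C$. Define $t':J\to C$ by
$$t'(j)=\{s\in2^{<\omega}:\ s\subset t(i)\text{ for some }i\in f^{-1}(j)\}.$$
We claim that in $M$, for all $w\in{}^*J$ and $r\in C$,
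$$\exists z\in{}^*I\ \bigl({}^*f(z)=w\wedge\hat t(z)=r\bigr)\iff\forall k\ \ r{\restriction}k\in\widehat{t'}(w).\tag{2}$$

Write $w=(j_n)/\mathcal U$. Suppose $z=(i_n)/\mathcal U$ witnesses the left side, and fix $k$. For almost all $n$ we have $f(i_n)=j_n$ and $r{\restriction}k\subset t(i_n)$, hence $r{\restriction}k\in t'(j_n)$. This gives the right side.

Now assume the right side. For almost all $n$ there is a largest $k_n\le n$ with $r{\restriction}k_n\in t'(j_n)$. For these $n$, choose $i_n\in f^{-1}(j_n)$ with $r{\restriction}k_n\subset t(i_n)$. Since $\mathcal U$ is nonprincipal, for each $k$ we have $k_n\ge k$ for almost all $n$. So $z=(i_n)/\mathcal U$ witnesses the left side. This proves (2).

Let $c'_j$ be the set of $y'\in Y$ for which there are $i\in f^{-1}(j)$ and $y\in c_i$ such that
$$y(x){\restriction}k\in y'(x)\qquad\text{for all }x\in X\text{ and }k<\omega.$$
By (2), $\Delta f$ maps $[c,t]$ into $[c',t']$.

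Conversely, let $(j,v)\in[c',t']$, with witnesses $i$ and $y$. For each $x\in X$, (2) gives $z\in{}^*I$ with ${}^*f(z)=v(x)$ and $\hat t(z)=y(x)$. Let $u(x)$ be the least such $z$ in a well-ordering of ${}^*I$ that belongs to $M$. Then $u\in U$, $(i,u)\in[c,t]$, and $\Delta f(i,u)=(j,v)$. So $[c',t']$ is the direct image.

*The tripos axioms.* Direct image is left adjoint to inverse image, and $\neg\exists_f\neg$ is right adjoint to it. The Beck–Chevalley condition holds because $\Delta$ preserves pullbacks. The two projections of $\mathcal N\times C$ form a code over that set, and every code $(c,t)$ is its inverse image under $i\mapsto(c(i),t(i))$. So this code is a generic predicate. ∎

### 4.3 The algebra

We work in $M$. By Miquel's completeness theorem [M2, Theorem 1.1], every tripos over Set is isomorphic to the tripos of an implicative algebra. Let $(A,\preccurlyeq,\to,S)$ be such an algebra for $\mathsf P$. It is classical, because Peirce's law holds in the Boolean algebra $\mathsf P(A\times A)$. It is consistent, because $\Delta1$ is a singleton and so $\bot\ne\top$ in $\mathsf P(1)$.

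Define $\mathcal A$ as in the proof of [M1, Theorem 4.19]:

- $\Lambda=\Pi=A$, with the application of $A$;
- $a\cdot b=(a\to b)$ and $\mathsf k_a=(a\to\bot)$;
- the pole is $\preccurlyeq$, and the proof-like terms are the members of $S$;
- each combinator is its interpretation in $A$.

This is a realizability algebra in Krivine's sense. The closure rules of the pole for application and for $\mathsf B,\mathsf C,\mathsf I,\mathsf K,\mathsf W$ follow from two facts in [M1, §2.4]: $ab\preccurlyeq c$ is equivalent to $a\preccurlyeq(b\to c)$, and $\beta$-reduction is increasing. The rules for $\mathsf{cc}$ and $\mathsf k_a$ follow from $\mathsf{cc}\preccurlyeq((\neg a\to a)\to a)$ and the variance of $\to$. The algebra is coherent because $\bot\notin S$.

Let $\Omega=\mathcal P(\Pi)$. The predicates of the tripos $\mathsf P_{\mathcal A}$ over $I$ are represented by functions $g:I\to\Omega$. We have $g\le g'$ when one proof-like term realizes $g(i)\to g'(i)$ for all $i$. Implication is pointwise, and
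$$(\forall_fg)(j)=\bigcup_{f(i)=j}g(i).$$
By the proof of [M1, Theorem 4.19], $\mathsf P_{\mathcal A}$ is isomorphic to the tripos of $A$. Fix an isomorphism $\Phi:\mathsf P_{\mathcal A}\to\mathsf P$. Being a natural order isomorphism, it preserves connectives and quantifiers.

### 4.4 A realizability model inside $U$

Let $N=\bigcup_{I\in M}\Delta I$, a class of $U$. Interpret each function symbol $f$ by $\Delta f$, that is, by applying $\Delta$ to the restrictions of $f$ to sets.

Let $T\subseteq\Delta\Omega$ be the set denoted by $\Phi(\mathrm{id}_\Omega)$. For $g:M^n\to\Omega$ definable in $M$, put
$$g^N=\{\bar x\in N^n:\ \Delta g(\bar x)\in T\}.$$
By naturality, $g^N\cap(\Delta I)^n$ is the set denoted by $\Phi(g{\restriction}I^n)$. Interpret each of the three relation symbols $R$ by $\|x\,R\,y\|^N$.

**Lemma 4.2.** *Every formula $F(\bar x)$ defines the class $\|F\|^N$ in $N$. In particular, $N$ is a realizability model of $\mathcal A$.*

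*Proof.* We use induction on $F$. The atomic case follows from the functoriality of $\Delta$. The connectives are preserved by $\Phi$.

Consider $\forall y\,F(\bar x,y)$ with $\bar x\in(\Delta I)^n$. By Collection in $M$, every sufficiently large set $J$ satisfies
$$\|\forall y\,F(\bar\imath,y)\|=\bigcup_{j\in J}\|F(\bar\imath,j)\|\qquad\text{for all }\bar\imath\in I^n.$$
The right side is universal quantification along $I^n\times J\to I^n$, which $\Phi$ preserves. So $\bar x\in\|\forall y\,F\|^N$ if and only if $(\bar x,y)\in\|F\|^N$ for all $y\in\Delta J$. This holds for all sufficiently large $J$, and the sets $\Delta J$ exhaust $N$. This completes the induction.

A realized sentence represents the top element of $\mathsf P_{\mathcal A}(1)$, so it is true in $N$. ∎

**Lemma 4.3.** *$N_\in\cong U$.*

*Proof.* We begin with an observation. Suppose $g:I\to\Omega$ is $\emptyset$ outside $K\subseteq I$, and let $\iota:K\to I$ be the inclusion. Then $\forall_\iota\bot\le g$. Applying $\Phi$, we get:
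$$\text{the set denoted by }\Phi(g)\text{ contains }\Delta I\setminus\Delta K.\tag{3}$$

*Step 1: $N_\in$ is isomorphic to a transitive class of $U$.* We have $\|i\not\varepsilon j\|=\emptyset$ unless $i\in\operatorname{trcl}(j)$. By (3), if $x,y\in\Delta I$ and $x\,\varepsilon\,y$, then
$$(x,y)\in\Delta\{(i,j)\in I^2:i\in\operatorname{trcl}(j)\}.$$
Looking at first coordinates, we see that $\varepsilon$ is well-founded in $U$. It is also set-like: if $y\in\Delta J$ with $J$ transitive, then every $x\,\varepsilon\,y$ lies in $\Delta J$.

So in $U$ we can define $v(y)=\{v(x):x\,\varepsilon\,y\}$ by recursion. By (R1) and $\varepsilon$-induction, $x\simeq y$ if and only if $v(x)=v(y)$. Hence $v$ induces an isomorphism from $N_\in$ onto a transitive class $U'\subseteq U$ that satisfies ZF.

*Step 2: every coded set $E\subseteq(\Delta I)^n$ is a small class of $N$.* Choose $g:I^n\to\Omega$ such that $\Phi(g)$ denotes the complement of $E$. Put
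$$p=\{(\bar\imath,\pi):\bar\imath\in I^n,\ \pi\in g(\bar\imath)\}.$$
Then $\|\bar\imath\not\varepsilon p\|$ is $g(\bar\imath)$ on $I^n$ and $\emptyset$ elsewhere. By Lemma 4.2 and (3), $E=\{\bar x:\bar x\,\varepsilon\,p\}$.

*Step 3: if $2\subseteq I$, every subset of $(I\times2^X)^n\subseteq(\Delta I)^n$ with an invariant name is coded.* Let $t(i_1,\dots,i_n)$ record, for each $k$, whether $i_k$ is $0$, $1$ or neither. For $u:X\to{}^*(I^n)$, the function $\hat t\circ u$ determines whether $u$ takes its values in $2^n$, and if so it determines $u$. Membership of $(\bar\imath,u)$ in the given set therefore depends only on $\bar\imath$ and $\hat t\circ u$. The corresponding sets $c_{\bar\imath}\subseteq Y$ have invariant names by §4.1.

*Step 4: $U'=U$.* Let $Z$ be either a transitive set of $M$ or the set $X$. Define an injection $e:Z\to I\times2^X$ as follows.

- If $Z\in M$, take $I=Z\cup2$ and $e(z)=(z,\mathbf 0)$, where $\mathbf 0$ is the constant function.
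- If $Z=X$, take $I=2$ and $e(z)=(0,\mathbf 1_{\{z\}})$, where $\mathbf 1_{\{z\}}$ is the characteristic function of $\{z\}$.

The sets $e[Z]$ and $E=\{(e(z),e(z')):z\in z'\in Z\}$ have invariant names. By Steps 2 and 3 they are small classes of $N$. The relation $E$ is well-founded in $U$, hence in $N$.

By recursion inside $N$, define $h:e[Z]\to N_\in$ by $h(y)=\{h(x):x\mathrel Ey\}$. Its range is a set of $N_\in$. Identifying $N_\in$ with $U'$, $\in$-induction in $U$ gives $h(e(z))=z$. So $Z\in U'$.

Thus $U'$ is an inner model that includes $M$ and contains $X$. Hence $U'\supseteq M(X)=U$. ∎

Lemmas 4.2 and 4.3 prove part 1 of Theorem B.

For part 2, a sentence $\varphi$ is realized exactly when $\Phi(\|\varphi\|)$ is the top element of $\mathsf P(1)$. This means that it denotes $\Delta1$ in every extension $U$. By the two lemmas, that happens exactly when every $U$ satisfies $\varphi$, that is, when $\mathcal S$ forces $\varphi$. ∎

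## 5. Proofs of the corollaries

*Corollary 1.* Necessity is Proposition 3.7. Conversely, by (S2), a countable model of ZF + SVC is a symmetric extension of a countable model of ZFC. Expand the latter by a global well-ordering and apply Theorem B. ∎

*Corollary 2.* By the completeness theorem, it suffices to check the equivalence in every countable model of ZFC. We expand that model to a ground model $M$.

If a symmetric system in $M$ forces $\varphi$, Theorem B gives a coherent algebra in which $\varphi$ is realized.

Conversely, suppose $\varphi$ is realized in a coherent algebra of $M$. The realized sentences are consistent, so they have a countable model $N$, and $N_\in\models\varphi$. By Theorem A, some condition of some symmetric system in $W$ forces $\varphi$. The set of conditions that force $\varphi$ is invariant under the group, and restricting to it gives a system that forces $\varphi$. The existence of such a system is a first-order statement. Since $M\prec W$, it holds in $M$. ∎

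*Corollary 3.* Combine Theorem A with (S1) and (S2). ∎

These results also show what realizability cannot do. Every $N_\in$ has a proper class of regular cardinals, since it has a generic extension satisfying ZFC. So the statement that all uncountable well-ordered cardinals are singular is never realized in a coherent set-sized algebra over ZFC, although Gitik [Gi] proved it consistent with ZF relative to large cardinals.

## 6. Proof of Theorem C

Let $\mathsf P$ be a tripos over Set with generic predicate $\mathrm{Tr}\in\mathsf P(\Sigma)$. Each $\mathsf P(I)$ is isomorphic to the lattice of subobjects of the constant object on $I$ in the associated topos [HJP]. If that topos is a Grothendieck topos, every $\mathsf P(I)$ is therefore complete. This is all we use.

Regard each $i\in I$ as a map $1\to I$, and put
$$\sigma_I=\bigvee_{i\in I}\exists_i\top\ \in\ \mathsf P(I).$$

Let $m:J\to I$ be injective. The map $m^*$ preserves joins, since it has a right adjoint. By Beck–Chevalley, $m^*\exists_i\top=\exists_j\top$ if $i=m(j)$. If $i$ is not in the range of $m$, then $m^*\exists_i\top=\bot$, because genericity of $\mathrm{Tr}$ makes $\mathsf P(\emptyset)$ a singleton. Hence $m^*\sigma_I=\sigma_J$.

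We claim that $\sigma_J=\top$ for every $J$. We may assume that $J$ is nonempty. Choose $I$ with $|I|>|\Sigma\times J|$, and write $\sigma_I=f^*\mathrm{Tr}$ with $f:I\to\Sigma$. Some fibre of $f$ has size at least $|J|$, so there is an injection $m:J\to I$ with $f\circ m$ constant. Then $\sigma_J=(f\circ m)^*\mathrm{Tr}$ is the reindexing of some $a\in\mathsf P(1)$ along $J\to1$. Restricting to a point of $J$ gives $a=\sigma_1=\top$. This proves the claim.

Now let $H=\mathsf P(1)$, and consider the natural map
$$\mathsf P(J)\to H^J,\qquad p\mapsto(j^*p)_{j\in J}.$$
It reflects the order. Indeed, if $j^*p\le j^*q$ for all $j$, then $\exists_j\top\le(p\to q)$ for all $j$. So $\top=\sigma_J\le(p\to q)$, and $p\le q$.

It is also surjective. Given $(h_j)_{j\in J}$, choose $f(j)\in\Sigma$ with $f(j)^*\mathrm{Tr}=h_j$, and take $p=f^*\mathrm{Tr}$.

Hence $\mathsf P$ is naturally isomorphic to $J\mapsto H^J$. Since $H$ is determined by the topos, so is $\mathsf P$. ∎
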